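\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{The inverse Littlewood-Offord problem in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which polynomials in $n$ independent random signs vanish with probability at least $n^{-B}$? For linear forms this is the subject of the inverse Littlewood-Offord theorems of Tao and Vu and of Nguyen and Vu. Here we give an answer in every degree. We show that once at most $n^\epsilon$ signs have been exposed, any polynomial $f$ of bounded degree lies in the ideal generated by a bounded number of integer polynomials with coefficients of size $n^{O(1)}$, and that their common zeros account for the whole event $f=0$, up to probability $n^{-B}$. There are corresponding statements for systems of polynomials and for small balls. As a special case we prove Costello's conjecture that the matrix of a concentrated bilinear form is the sum of a low rank matrix, a matrix with entries in a short progression, and a sparse matrix. For quadratic polynomials we also find such a decomposition in which the size of the progression is optimal up to logarithmic factors.
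\end{abstract}
\maketitle

\section{Introduction: The Inverse Littlewood-Offord Problem}

Let $\xi=(\xi_1,\dots,\xi_n)$ be uniform on $\{1,-1\}^n$. Sharpening a bound of Littlewood and Offord \cite{LO}, Erd\H{o}s \cite{Erd} showed that a linear form in $\xi$ with nonzero coefficients takes any given value with probability $O(n^{-1/2})$. For most forms the true probability is far smaller, and Tao and Vu \cite{TV} proposed describing the exceptions.

\begin{question}\label{q:linear}
For which $a_1,\dots,a_n$ does $\sum a_i\xi_i$ take some value with probability at least $n^{-B}$?
\end{question}

By a \textbf{progression} of rank $r$ we mean a set $\{\sum_{i=1}^r c_iv_i: c_i\in\Z,\ |c_i|\le N_i\}$ with integers $N_i\ge0$. Its volume is $\prod(2N_i+1)$. If the $a_i$ come from a progression of bounded rank and polynomial volume, then the sum has only polynomially many possible values. The converse is due to Tao and Vu \cite{TV}, and the optimal volume was found by Nguyen and Vu \cite{NV}.

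\begin{theorem}\label{thm:linear}
Fix $B,\epsilon>0$, and suppose $\rho:=\sup_c\P(\sum a_i\xi_i=c)\ge n^{-B}$. Then all but $n^\epsilon$ of the $a_i$ lie in a progression of rank $O(1)$ and volume $n^{O(1)}$. Moreover, all but $\epsilon n$ of them lie in a progression of some rank $r=O(1)$ and volume $O(\rho^{-1}n^{-r/2})$.
\end{theorem}

Polynomials of higher degree entered the subject largely through the work of Costello, Tao and Vu \cite{CTV} on symmetric random matrices. The analogue of Erd\H{o}s's bound is now understood. It was proved up to a factor $n^{o(1)}$ by Costello \cite{Cos} for quadratics and by Meka, Nguyen and Vu \cite{MNV} in general. The extra factor was removed by Kwan and Sauermann \cite{KS2} for quadratics, and very recently in all degrees \cite{Gre} (see also \cite{OAI}). The analogue of Question \ref{q:linear} has remained open.

\begin{question}\label{q:poly}
Which polynomials of degree $d$ in $\xi$ take some value with probability at least $n^{-B}$?
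\end{question}

The difficulty is that concentration now has an algebraic source as well as an arithmetic one. The product $(\xi_1+\dots+\xi_n)h(\xi)$ vanishes often, whatever the coefficients of $h$ may be. Costello conjectured that for bilinear forms these two sources explain everything.

\begin{conjecture}[{\cite[Conjecture 1]{Cos}}]\label{conj:costello}
Fix $B>0$. Let $A$ be a large $n\times n$ matrix with nonzero entries, let $x,y$ be independent copies of $\xi$, and suppose $\sup_c\P(x^TAy=c)>n^{-B}$. Then $A=A_1+A_2+A_3$, where $A_1$ has rank $O(1)$, the entries of $A_2$ lie in a progression of rank $O(1)$ and volume $n^{O(1)}$, and $A_3$ has at most $n^2/\log n$ nonzero entries.
\end{conjecture}

(The volume bound is printed in \cite{Cos} as a constant $a_3$. We read it as $n^{a_3}$, since every matrix with entries in $\{1,\dots,n\}$ satisfies the hypothesis for a suitable $B$.)

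The closest earlier result is due to Nguyen \cite{Ngu}. He showed that for a polynomially concentrated quadratic form, almost every row of the matrix becomes a concentrated linear form once a rational combination of a few fixed rows is subtracted. This gives a different progression for each row. The algebraic side of the problem has been studied by Kwan and Sauermann \cite{KS1}, by Grebennikov and Kwan \cite{GK}, and by Jin, Kwan, Sauermann and Wang \cite{JKSW}. The last paper singles out the interplay of algebra and arithmetic as a goal for the subject. It notes that Nguyen's theorem is the only result to treat both, and that even a general conjecture for quadratic polynomials has been lacking.

\section{Statement of Main Results}

We regard polynomials as functions on the cube, so they may be taken to be multilinear. Their coefficients lie in $\R^m$, with the Euclidean norm $|\cdot|$. This covers complex polynomials, and systems of any number of polynomials. An \textbf{integer polynomial} has coefficients in $\Z$, and its \textbf{height} is the largest absolute value of a coefficient.

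Suppose $f=\sum G_ih_i$, where there are boundedly many $G_i$ and each is an integer polynomial of height $n^{O(1)}$. The vector $(G_i(\xi))$ takes only polynomially many values, and $f$ vanishes whenever this vector does, regardless of the $h_i$. This one mechanism contains both sources of concentration. Our main result is that there is no other. The reader may wish to take $\beta=0$ at first.

\begin{theorem}\label{thm:main}
For all $d\ge1$ and $B,\epsilon>0$ there is a $C$ such that the following holds for $n\ge C$. Let $f:\{1,-1\}^n\to\R^m$ be any polynomial of degree at most $d$, and let $\beta\ge0$. Then the cube can be partitioned into subcubes, each obtained by fixing at most $n^\epsilon$ coordinates, and each subcube can be assigned integer polynomials $G_1,\dots,G_k$ and $\R^m$-valued polynomials $h_1,\dots,h_k$, so that
\begin{itemize}
\item[(i)] $k\le C$, each $G_i$ has height at most $n^C$, and $\deg G_i+\deg h_i\le d$;
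\item[(ii)] $|f-\sum_iG_ih_i|\le\beta n^C$ throughout the subcube;
\item[(iii)] with probability at least $1-n^{-B}$, either $|f(\xi)|>\beta$ or all of the $G_i$ assigned to the subcube containing $\xi$ vanish at $\xi$.
\end{itemize}
\end{theorem}

\begin{remark}
When $\beta=0$, (ii) is an identity, and so
\begin{equation*}
0\le\P(f(\xi)=0)-\P(G_1(\xi)=\dots=G_k(\xi)=0)\le n^{-B}.
\end{equation*}
Thus the condition in the theorem is sufficient as well as necessary for concentration, and no power of $n$ is lost in the probability. The $G_i$ can also be merged into the one polynomial $\sum M^iG_i$, for a suitable integer $M=n^{O(1)}$. So on each subcube, $f$ has essentially the same zeros as a single integer polynomial of degree at most $d$ and polynomial height.
\end{remark}

\begin{remark}
The bound $n^\epsilon$ cannot be replaced by a function $s(n)=n^{o(1)}$. Take $C+1$ disjoint blocks of variables, each of the least even size exceeding $s(n)$, and let $f$ be a combination of the block sums with rationally independent coefficients. Then $\P(f=0)=n^{-o(1)}$. But on each subcube every block keeps a free variable, so $f$ is not a combination of $C$ integer polynomials there.
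\end{remark}

Theorem \ref{thm:main} will follow from a description of the leading coefficients of a concentrated polynomial. It extends the first half of Theorem \ref{thm:linear} to every degree.

\begin{theorem}\label{thm:top}
For all $d\ge1$ and $B,\epsilon>0$ there is a $C$ such that the following holds for $n\ge C$. Let $f:\{1,-1\}^n\to\R^m$ have degree at most $d$, and suppose $\P(|f(\xi)|\le\beta)\ge n^{-B}$ for some $\beta\ge0$. Then there are a set $W$ of at most $n^\epsilon$ indices and homogeneous polynomials $g_1,h_1,\dots,g_k,h_k$, with $k\le C$, such that
\begin{itemize}
\item $g_i$ is an integer polynomial of positive degree and height at most $n^C$, and $h_i$ is $\R^m$-valued of degree $d-\deg g_i$;
\item for each $d$-element set $I$ disjoint from $W$, the coefficients of $\prod_{i\in I}x_i$ in $f$ and in $\sum g_ih_i$ differ by at most $\beta n^C$.
\end{itemize}
\end{theorem}

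\begin{remark}
Every such sum occurs. If $(c_i)$ is the most likely value of $(g_i(\xi))$, then $\sum(g_i-c_i)h_i$ has the same terms of degree $d$ and vanishes with probability $n^{-O(1)}$.
\end{remark}

Apply Theorem \ref{thm:top} with $\beta=0$ to $x^TAy-c$. A term with $\deg g_i=1$ contributes a matrix of rank at most two. A term with $\deg g_i=2$ contributes a scalar times an integer matrix of polynomial height. We obtain the following.

\begin{corollary}
Conjecture \ref{conj:costello} holds for complex matrices. The entries of $A$ need not be nonzero, and for any fixed $\epsilon>0$ the support of $A_3$ can be covered by $n^\epsilon$ rows and columns.
\end{corollary}

Our last result is a quadratic analogue of the second half of Theorem \ref{thm:linear}.

\begin{theorem}\label{thm:quad}
For every $B>0$ there is a $C$ such that the following holds for $n\ge C$. Let $f$ be a complex quadratic polynomial with $\rho:=\sup_c\P(f(\xi)=c)\ge n^{-B}$, and let $A$ be the symmetric matrix whose $(i,j)$ entry is the coefficient of $x_ix_j$. Then $A=A_1+A_2+A_3$, where $A_1$ has rank at most $\log^7n$, $A_3$ has at most $n^2/\log n$ nonzero entries, and the entries of $A_2$ lie in a progression of some rank $r\le C$ and volume at most
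\begin{equation*}
\rho^{-1}n^{-r}\log^Cn .
\end{equation*}
\end{theorem}

\begin{remark}
The volume is optimal up to the logarithmic factor. By Chebyshev's inequality, a quadratic form with coefficients in a progression of rank $r$ and volume $V$ takes some value with probability $\Omega_r(V^{-1}n^{-r})$.
\end{remark}

The proofs use several known ideas. Decoupling comes from \cite{CTV}, averaging over disjoint blocks from Hal\'asz \cite{Hal}, and maximal dissociated tuples from \cite{TV}. Expanding around a point of maximal rank goes back to Flanders \cite{Fla} and Schmidt \cite{Sch}. Our use of it is closest to that of Cohen and Moshkovitz \cite{CM}, who showed that biased tensors over large finite fields have low partition rank. Lemma \ref{lemma:small}(b) is an analogue of Lovett's subadditivity of analytic rank \cite{Lov}. The new ingredient is Lemma \ref{lemma:step}, which carries out the expansion for approximate relations, away from the diagonal, and with control of heights.

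We prove Theorem \ref{thm:top} in the next section, and deduce Theorems \ref{thm:main} and \ref{thm:quad} in the two sections after it. Throughout, $n$ is large in terms of the fixed parameters, $\epsilon\le1$, $[n]=\{1,\dots,n\}$ and $e(t)=e^{2\pi it}$.

\section{The Proof of Theorem \ref{thm:top}}

By rescaling, we may assume $\beta=1$ whenever $\beta>0$. The case $\beta=0$ follows by letting $\beta$ tend to $0$. Indeed, there are finitely many choices of $W$ and the $g_i$, so one choice serves for arbitrarily small $\beta$, and for that choice the coefficient arrays of the sums $\sum g_ih_i$ form a closed subspace.

Let $T:(\R^n)^d\to\R^m$ be the multilinear map for which $T(e_{i_1},\dots,e_{i_d})$ is the coefficient of $x_{i_1}\cdots x_{i_d}$ in $f$ if the indices are distinct, and is zero otherwise. We will test $T$ on the following random vectors.

\begin{definition}
The \textbf{$t$-walk on $S\subseteq[n]$} is the random vector in $\Z^n$ which vanishes outside $S$, and whose coordinates in $S$ are independent sums of a Poisson$(t/2)$ number of random signs.
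\end{definition}

Its characteristic function is
\begin{equation*}
\E\, e(\alpha\cdot w)=\exp\Big(-t\sum_{i\in S}\sin^2\pi\alpha_i\Big).
\end{equation*}
In this section we fix $b=\lfloor n^{\epsilon/2d}\rfloor$ and write $\psi_L(v)=\exp(-|v|^2/n^{2L})$.

\begin{definition}
A \textbf{$k$-test} is a tuple $S=(S_1,\dots,S_k)$ of pairwise disjoint subsets of $[n]$. A $k$-linear map $M$ with values in $\R^m$ is \textbf{$L$-small on $S$} if
\begin{equation*}
\E\,\psi_L(M(w_1,\dots,w_k))\ge n^{-L},
\end{equation*}
where the $w_a$ are independent $b$-walks on the $S_a$.
\end{definition}

We allow $k=0$. In that case $M$ is a vector, and if it is $L$-small then $|M|\le n^{L+1}$.

\begin{definition}
Integer vectors $z_1,\dots,z_l$ and a $(d-l)$-test $S$ are \textbf{$(\Omega,N)$-admissible} if the supports of the $z_a$ and the sets $S_a$ are pairwise disjoint subsets of $\Omega$, and all $\|z_a\|_1$ and $|S_a|$ are at most $N$. A $d$-linear map $T$ is \textbf{$(l,L,N)$-flat on $\Omega$} if $T(z_1,\dots,z_l,\cdot)$ is $L$-small on $S$ for every such choice.
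\end{definition}

For $l=0$ flatness says that $T$ is concentrated on every small set of variables. For $l=d$ it says that the coefficients of $T$ are small. We will pass from one to the other an argument at a time, subtracting terms of the following kind.

\begin{definition}
A $d$-linear map is \textbf{simple} if it is the product of an integer multilinear form $g$ in a nonempty set of its arguments and an $\R^m$-valued multilinear map in the rest. Its height is that of $g$.
\end{definition}

Theorem \ref{thm:top} is a consequence of two lemmas.

\begin{lemma}\label{lemma:start}
If $\P(|f(\xi)|\le1)\ge n^{-B}$, then $T$ is $(0,2^dB+1,\log^2n)$-flat on a set which omits at most $db^d\log^2n$ indices.
\end{lemma}

\begin{lemma}\label{lemma:step}
For every $L\ge1$ there is an $L'=L'(L,d,\epsilon)$ with the following property. Let $0\le l<d$ and $\log^{3/2}n\le N\le\log^2n$, and let $T$ be any $d$-linear map which is $(l,L,N)$-flat on $\Omega$. Then there are a set $\Omega'\subseteq\Omega$ with $|\Omega\setminus\Omega'|\le L'N$ and a sum $T'$ of at most $L'$ simple maps of height at most $n^{L'}$ such that $T-T'$ is $(l+1,L',N/L')$-flat on $\Omega'$.
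\end{lemma}

To deduce the theorem, apply Lemma \ref{lemma:start} and then Lemma \ref{lemma:step} $d$ times. We obtain a set $W$ of size $O(n^{\epsilon/2}\log^2n)\le n^\epsilon$ and a sum of $O(1)$ simple maps of height $n^{O(1)}$. This sum is within $n^{O(1)}$ of $T$ on every tuple of distinct basis vectors with indices outside $W$. Now set all $d$ arguments equal to $x$ and divide by $d!$. Each simple map becomes a product $g_ih_i$ of the required form. The coefficient of $\prod_{i\in I}x_i$ is the average of $d!$ coefficients of the multilinear map, so it is within $n^{O(1)}$ of the corresponding coefficient of $f$.

\subsection{Some properties of small maps}

The function $\psi_L$ is the characteristic function of a Gaussian. So for any linear map $a:\R^n\to\R^m$ there is a random $\alpha\in\R^n$ with $\psi_L(a(x))=\E\,e(\alpha\cdot x)$ for all $x$. If $X$ is a random vector with characteristic function $\phi_X$, then
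\begin{equation}\label{eqn:fourier}
\E\,\psi_L(a(X))=\E\,\phi_X(\alpha).
\end{equation}
This gives a \textit{comparison principle}: the expectation of $\psi_L(M(X_1,\dots,X_k))$, for independent symmetric $X_a$, does not decrease if one of the $X_a$ is replaced by a vector with a pointwise larger characteristic function. We will also use repeatedly that $|\sin(s+t)|\le|\sin s|+|\sin t|$.

\begin{lemma}\label{lemma:small}
Let $L\ge1$ and $r\ge1$ be fixed.
\begin{itemize}
\item[(a)] Smallness is preserved if we increase $L$ or shrink the sets of the test.
\item[(b)] If the $k$-linear maps $M_1,\dots,M_r$ are $L$-small on $S$, and $c_1,\dots,c_r$ are real numbers with $|c_i|\le n^L$, then $\sum c_iM_i$ is $3r^{k+1}L$-small on $S$.
\item[(c)] Let $R=\lceil6d(L+1)/\epsilon\rceil$. Suppose $M$ is $L$-small on the $(k+1)$-test $(S_0,S)$, and that $y_1,\dots,y_R$ are integer vectors supported on $S_0$ with $\|y_j\|_1\le\log^2n$. Then there is a nonzero $c\in\Z^R$ with all $|c_j|\le n$ such that $M(\sum c_jy_j,\cdot)$ is $(L+1)$-small on $S$.
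\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the comparison principle.

For (b), let $\phi$ be the characteristic function of a walk $w$. Then $\phi(\alpha_1+\dots+\alpha_r)\ge\prod_i\phi(\alpha_i)^r$. For linear maps $a_1,\dots,a_r$, take independent $\alpha_i$ as in \eqref{eqn:fourier}. By Jensen's inequality,
\begin{equation}\label{eqn:merge}
\E\prod_i\psi_L(a_i(w))=\E\,\phi\Big(\sum_i\alpha_i\Big)\ge\Big(\prod_i\E\,\psi_L(a_i(w))\Big)^r.
\end{equation}
Let $P_j$ be the expectation of $\prod_i\psi_L(M_i)$ when the $M_i$ share their first $j$ arguments and are given independent copies of the others. Then $P_0\ge n^{-rL}$. Applying \eqref{eqn:merge} to argument $j+1$, and then Jensen's inequality to the other arguments, gives $P_{j+1}\ge P_j^r$. Hence $P_k\ge n^{-r^{k+1}L}$. Finally, $\psi_{3L}(\sum c_iv_i)\ge\prod\psi_L(v_i)$ for all $v_1,\dots,v_r$, by Cauchy-Schwarz.

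For (c), let $c$ be the $b'$-walk on $[R]$, where $b'=b/(R\log^4n)$. Since
\begin{equation*}
\sin^2\pi(y_j\cdot\alpha)\le\|y_j\|_1^2\sum_{i\in S_0}\sin^2\pi\alpha_i,
\end{equation*}
the characteristic function of $\sum c_jy_j$ is at least that of the $b$-walk on $S_0$. Therefore
\begin{equation*}
\E_c\E_w\,\psi_L\Big(M\Big(\sum c_jy_j,w\Big)\Big)\ge n^{-L}.
\end{equation*}
We have $\P(c_j=0)=\int_0^1e^{-b'\sin^2\pi\alpha}d\alpha\le b'^{-1/2}$, so $\P(c=0)\le n^{-\epsilon R/6d}\le n^{-L-1}$. Since $b\le\sqrt n$, the probability that some $|c_j|$ exceeds $n$ is at most $e^{-n}$. So one of the remaining values of $c$ has inner expectation at least $n^{-L}/2$.
\end{proof}

\subsection{The proof of Lemma \ref{lemma:start}}

Let $L=2^dB+1$. We claim that among any $b^d$ $d$-tests which involve disjoint sets of indices, there is one on which $T$ is $L$-small. This suffices: take a maximal disjoint family of tests, with sets of size at most $\log^2n$, on which $T$ is not $L$-small, and delete all of their indices.

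Label the given tests as $S^\tau$ with $\tau\in[b]^d$, and let $X_a=\bigcup_\tau S_a^\tau$. Let $\xi'$ be an independent copy of $\xi$. For $\omega\in\{0,1\}^d$, form $\xi^\omega$ from $\xi$ by using the coordinates of $\xi'$ on each $X_a$ with $\omega_a=1$. By $d$ applications of Cauchy-Schwarz, all $2^d$ of the inequalities $|f(\xi^\omega)|\le1$ hold with probability at least $n^{-2^dB}$. Moreover,
\begin{equation*}
\sum_\omega(-1)^{\omega_1+\dots+\omega_d}f(\xi^\omega)=2^dT(\eta_1,\dots,\eta_d),
\end{equation*}
where $\eta_a$ is the restriction of $(\xi-\xi')/2$ to $X_a$. It follows that $\E\,\psi_L(T(\eta_1,\dots,\eta_d))\ge n^{-L}$.

Let $X_{a,j}$ be the union of those $S_a^\tau$ with $\tau_a=j$. By the AM-GM inequality, the characteristic function of $\eta_a$ satisfies
\begin{equation*}
\prod_{i\in X_a}\cos^2\pi\alpha_i\le\exp\Big(-\sum_{i\in X_a}\sin^2\pi\alpha_i\Big)\le\frac1b\sum_{j=1}^b\exp\Big(-b\sum_{i\in X_{a,j}}\sin^2\pi\alpha_i\Big).
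\end{equation*}
The right side is the characteristic function of the $b$-walk on a randomly chosen $X_{a,j}$. By the comparison principle and averaging, there is a $\tau$ such that $T$ is $L$-small on $(X_{1,\tau_1},\dots,X_{d,\tau_d})$. These sets contain those of $S^\tau$, so the claim follows from Lemma \ref{lemma:small}(a).

\subsection{The proof of Lemma \ref{lemma:step}}

For each $z=(z_1,\dots,z_l)$, Lemma \ref{lemma:small}(c) says that the map $y\mapsto T(z,y,\cdot)$ has bounded rank modulo small maps. We will choose a point $p$ at which this rank is maximal, and expand the resulting linear dependences as power series around $p$. The coefficients of the series will be the forms $g$.

Let $k=d-l-1$, and let $R$ be as in Lemma \ref{lemma:small}(c). Let $K\ge R+1$ be a large constant. In this subsection, implied constants depend on $d$ and $R$ but not on $K$, and $K$ is chosen large compared with all of them. Put
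\begin{equation*}
\Lambda_j=K^j(L+1),\qquad N_j=N/K^{j+1}.
\end{equation*}

\begin{definition}
A \textbf{configuration} of length $r$ and level $j$ consists of $z=(z_1,\dots,z_l)$, vectors $y_1,\dots,y_r$ and a $k$-test $S$, such that $(z,S)$ together with any one $y_i$ is $(\Omega,N_j)$-admissible. (If $r=0$ we require this with the zero vector in place of $y_i$.) It is \textbf{dependent} if there is a nonzero $c\in\Z^r$ with all $|c_i|\le n^{\Lambda_j}$ such that $\sum c_iT(z,y_i,\cdot)$ is $\Lambda_j$-small on $S$. Otherwise it is independent.
\end{definition}

Let $r_j$ be the greatest length of an independent configuration of level $j$. The supports of $R$ vectors in a configuration of level $0$ have total size at most $N$, so flatness and Lemma \ref{lemma:small}(c) give $r_0<R$. An independent configuration of level $j+1$ is also an independent configuration of level $j$, so $r_0\ge r_1\ge\dots\ge0$. Hence there is a $j<R$ with $r_j=r_{j+1}$. Fix this $j$, and write $r=r_j$ and $\Lambda=\Lambda_j$.

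Fix an independent configuration $(p;u_1,\dots,u_r;S^0)$ of level $j+1$. Let $\Omega'$ be the result of deleting from $\Omega$ all of the $O(N)$ indices which it involves. The \textbf{height} of a rational number is the larger of the absolute values of its numerator and denominator. Clearing denominators and using Lemma \ref{lemma:small}(b), we see that because $K$ is large,
\begin{equation}\label{eqn:indep}
\parbox{0.8\textwidth}{if $\delta_1,\dots,\delta_r$ are rationals of height $n^{O(\Lambda)}$ and $\sum\delta_iT(p,u_i,\cdot)$ is $O(\Lambda)$-small on $S^0$, then every $\delta_i$ is zero.}
\end{equation}

Call a triple $(z,y,S)$ \textbf{new} if it is $(\Omega',N_{j+1})$-admissible. For $I\subseteq[l]$, let $z^I$ be the $l$-tuple whose $a$th entry is $z_a$ if $a\in I$ and $p_a$ otherwise. Given an array of numbers $\gamma_{i,J}$, with $1\le i\le r$ and $J\subseteq[l]$, define
\begin{equation}\label{eqn:defect}
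D_I=T(z^I,y,\cdot)-\sum_{i=1}^r\sum_{J\subseteq I}\gamma_{i,J}\,T(z^{I\setminus J},u_i,\cdot).
\end{equation}
Write $S^0\cup S$ for the componentwise union of the two tests.

\begin{claim}\label{claim:exist}
There is a $C_1=O(1)$ such that every new triple has an array $\gamma$ of rationals of height at most $H:=n^{C_1\Lambda}$ for which each $D_I$ is $C_1\Lambda$-small on $S^0\cup S$.
\end{claim}

\begin{proof}
Put $u_0=y$. For $t\in\{0,\dots,R\}^l$, let $z(t)=(p_a+t_az_a)_{a\le l}$. Then $(z(t);u_0,\dots,u_r;S^0\cup S)$ is a configuration of level $j$ and length $r+1$, so it is dependent. Let $c(t)$ be the corresponding coefficient vector.

Let $\mathcal F$ be the $\Q$-vector space with a basis of symbols $v_{I,i}$, for $I\subseteq[l]$ and $0\le i\le r$. We evaluate $v_{I,i}$ as $T(z^I,u_i,\cdot)$, and extend linearly. With $t^I=\prod_{a\in I}t_a$, the vector $v_i(t)=\sum_It^Iv_{I,i}$ evaluates to $T(z(t),u_i,\cdot)$. So each of the $O(1)$ vectors
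\begin{equation*}
\sigma_t=\sum_{i=0}^rc_i(t)v_i(t)
\end{equation*}
has integer coordinates of size at most $n^{2\Lambda}$, and evaluates to a map which is $\Lambda$-small on $S^0\cup S$. Let $\mathcal R$ be the span of the $\sigma_t$.

By Cramer's rule, a solvable system of $O(1)$ linear equations in $O(1)$ unknowns, with integer coefficients of size $n^{O(\Lambda)}$, has a solution of height $n^{O(\Lambda)}$. We use this twice.

First, $v_1(0),\dots,v_r(0)$ are linearly independent in $\mathcal F/\mathcal R$. Otherwise the system $\sum_{i\ge1}\delta_iv_i(0)=\sum_t\lambda_t\sigma_t$, with one of the $\delta_i$ set equal to $1$, has a solution of height $n^{O(\Lambda)}$. By Lemma \ref{lemma:small}(a) and (b), this contradicts \eqref{eqn:indep}.

Next, the wedge product $v_0(t)\wedge\dots\wedge v_r(t)$, taken in $\mathcal F/\mathcal R$, is a polynomial of degree at most $r+1\le R$ in each $t_a$. It vanishes on $\{0,\dots,R\}^l$, so it vanishes identically. Since $v_1(0),\dots,v_r(0)$ are independent, Cramer's rule gives
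\begin{equation*}
v_0(t)=\sum_{i=1}^r\gamma_i(t)v_i(t)\quad\text{in }\mathcal F/\mathcal R,
\end{equation*}
where the $\gamma_i$ are rational functions whose denominators do not vanish at $0$. Let $\gamma_{i,J}$ be the coefficient of $t^J$ in the power series of $\gamma_i$. Comparing coefficients of $t^I$ shows that the system
\begin{equation*}
v_{I,0}-\sum_{i=1}^r\sum_{J\subseteq I}\gamma_{i,J}v_{I\setminus J,i}=\sum_t\lambda_{I,t}\sigma_t\qquad(I\subseteq[l])
\end{equation*}
has a rational solution $(\gamma,\lambda)$. It therefore has one of height $n^{O(\Lambda)}$. The left side evaluates to $D_I$, and Lemma \ref{lemma:small}(b) applies to the right side.
\end{proof}

Call any array as in Claim \ref{claim:exist} \textbf{good} for the triple. A priori it depends on all of $z$, $y$ and $S$ in an arbitrary way. Let $z_J=(z_a)_{a\in J}$.

\begin{claim}\label{claim:linear}
There are multilinear forms $\Gamma_{i,J}$, with rational coefficients of height at most $H$, such that $\gamma_{i,J}=\Gamma_{i,J}(z_J,y)$ for every new triple and every good array.
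\end{claim}

\begin{proof}
We use induction on $|J|$. By the claim for the proper subsets of $J$,
\begin{equation*}
D_J=\Phi(z_J,y)-\sum_i\gamma_{i,J}T(p,u_i,\cdot),
\end{equation*}
where $\Phi$ is a fixed multilinear function of $(z_J,y)$. Consider two or three new triples with good arrays, and suppose that some signed sum of their values of $\Phi$ is zero. Each $D_J$ is $C_1\Lambda$-small on $S^0$. So Lemma \ref{lemma:small}(b) and \eqref{eqn:indep} show that the same signed sum of their values of $\gamma_{i,J}$ is zero.

With two triples, this shows that $\gamma_{i,J}$ depends only on $(z_J,y)$. With three, it shows that $\gamma_{i,J}$ is additive in each of these arguments, as long as the tuples involved are admissible. Define $\Gamma_{i,J}$ to equal $\gamma_{i,J}$ on tuples of distinct basis vectors with indices in $\Omega'$, and to vanish on the other tuples of basis vectors. Any admissible tuple can be broken down by removing one signed basis vector at a time, and this preserves admissibility. Hence $\gamma_{i,J}=\Gamma_{i,J}(z_J,y)$ in general.
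\end{proof}

\begin{claim}\label{claim:denom}
The least common denominator $q$ of the coefficients of $\Gamma=\Gamma_{i,J}$ is at most $H^\kappa$, where $\kappa=(2d)^d$.
\end{claim}

\begin{proof}
Suppose not. For a prime $\ell$, let $q_\ell$ be the largest power of $\ell$ dividing $q$. Choose a minimal set $\mathcal P$ of primes with $\prod_{\ell\in\mathcal P}q_\ell>H^\kappa$, so that $|\mathcal P|=O(\Lambda\log n)$. For each $\ell\in\mathcal P$, mark a coefficient of $\Gamma$ whose denominator is divisible by $q_\ell$. The marked coefficients involve a set $Y\subseteq\Omega'$ of $O(\Lambda\log n)\le N_{j+1}$ indices.

Let $s=|J|+1\le d$. Assign each index in $Y$ to one of the $s$ arguments of $\Gamma$ at random, and give it a random value in $\{0,1\}$. This produces an admissible tuple $\zeta$, so the denominator of $\Gamma(\zeta)$ is always at most $H$.

Fix $\ell\in\mathcal P$. With probability $s^{-s}$, the $s$ distinct indices of its marked coefficient are assigned to their own arguments. In that case $q\Gamma(\zeta)$ is a multilinear polynomial of degree $s$ in the $0/1$ values, and is nonzero modulo $\ell$. So its value is nonzero modulo $\ell$ with probability at least $2^{-s}$. When this happens, $q_\ell$ divides the denominator of $\Gamma(\zeta)$. The expected logarithm of that denominator is therefore at least $\kappa^{-1}\sum_{\ell\in\mathcal P}\log q_\ell>\log H$, a contradiction.
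\end{proof}

We can now finish. Define
\begin{equation*}
T'(z,y,\cdot)=\sum_{i=1}^r\sum_{J\subseteq[l]}\Gamma_{i,J}(z_J,y)\,T(z^{[l]\setminus J},u_i,\cdot).
\end{equation*}
In each term, the second factor is multilinear in exactly those arguments which do not appear in the first. By Claim \ref{claim:denom}, each term is a simple map of height at most $H^{\kappa+1}$. For every new triple, $(T-T')(z,y,\cdot)$ is the map $D_{[l]}$ of \eqref{eqn:defect}, and this is $C_1\Lambda$-small on $S$. Thus $T-T'$ is $(l+1,C_1\Lambda,N_{j+1})$-flat on $\Omega'$. Since $j<R$, Lemma \ref{lemma:step} follows.

\section{The Proof of Theorem \ref{thm:main}}

The idea is to condition on the values of the $g_i$ from Theorem \ref{thm:top}, which lowers the degree of $f$. There are polynomially many such values, and we must treat them all at once. Implied constants now depend on $d$, $B$ and $\epsilon$.

We build successively finer partitions at stages $t=d,d-1,\dots,-1$. At stage $t$, each subcube $Q$ carries the following data.
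\begin{itemize}
\item There are $O(1)$ pairs $(G_i,h_i)$ with $\deg G_i+\deg h_i\le d$, where $G_i$ is an integer polynomial of height $n^{O(1)}$.
\item There is a list $g=(g_1,\dots,g_s)$ of $O(1)$ integer polynomials of height $n^{O(1)}$. To each we attach a variable $c_i$ of weight $w_i\ge\max(1,\deg g_i)$. The weight of a monomial $c^\mu$ is $w(\mu)=\sum\mu_iw_i$.
\item There is a polynomial $F(c,x)=\sum_\mu c^\mu F_\mu(x)$, where $F_\mu$ is an $\R^m$-valued multilinear polynomial in the free variables of $Q$, of degree at most $\min(t,d-w(\mu))$. Negative degree means that $F_\mu=0$.
\end{itemize}
We require that for a constant $C_t\ge0$,
\begin{equation}\label{eqn:invariant}
\Big|f(x)-\sum_iG_i(x)h_i(x)-F(g(x),x)\Big|\le\beta n^{C_t}\quad\text{on }Q.
\end{equation}
At stage $d$ we take the whole cube, empty lists and $F=f$. At stage $-1$ we have $F=0$, so \eqref{eqn:invariant} gives (ii).

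We now pass from stage $t\ge0$ to stage $t-1$ on a subcube $Q$. The set $\mathcal B$ of values of $g$ on $Q$ has size $n^{O(1)}$. Call $c\in\mathcal B$ \textbf{popular} if
\begin{equation*}
\P\big(|F(c,\xi)|\le2\beta n^{C_t}\big)\ge n^{-B-1}/|\mathcal B|.
\end{equation*}
If $x\in Q$, $|f(x)|\le\beta$ and all of the current $G_i$ vanish at $x$, then $|F(g(x),x)|\le2\beta n^{C_t}$. A union bound over the unpopular values gives
\begin{equation}\label{eqn:unpopular}
\P\big(|f(\xi)|\le\beta,\ \text{all }G_i(\xi)=0,\ g(\xi)\text{ is unpopular}\ \big|\ \xi\in Q\big)\le n^{-B-1}.
\end{equation}

Let $\mathbf m(c)$ be the vector of all monomials $c^\mu$ with $w(\mu)\le d-t$. Let $T_\mu$ be the part of $F_\mu$ of degree $t$, and let $T^c=\sum c^\mu T_\mu$. Choose popular values $c^{(1)},\dots,c^{(r)}$ whose vectors $\mathbf m(c^{(j)})$ form a basis for the span of all popular $\mathbf m(c)$. Extend this to a basis of the whole space with standard basis vectors $e_\nu$. By Cramer's rule, there is a nonzero integer $\Delta$ such that, identically in $c$,
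\begin{equation*}
\Delta\,\mathbf m(c)=\sum_jp_j(c)\,\mathbf m(c^{(j)})+\sum_\nu P_\nu(c)\,e_\nu .
\end{equation*}
Here the $p_j$ and $P_\nu$ are integer combinations of the monomials in $\mathbf m(c)$, of height $n^{O(1)}$. Each $P_\nu$ vanishes at every popular value. It follows that
\begin{equation}\label{eqn:split}
T^c=\Delta^{-1}\sum_jp_j(c)\,T^{c^{(j)}}+\Delta^{-1}\sum_\nu P_\nu(c)\,T_\nu .
\end{equation}

Suppose $t\ge1$. Apply Theorem \ref{thm:top}, with $t$ for $d$ and $\epsilon/2$ for $\epsilon$, to each $F(c^{(j)},\cdot)$. Subdivide $Q$ by fixing the variables in the resulting $O(1)$ exceptional sets. A monomial of degree $t$ which contains a fixed or repeated variable now has lower degree. So on each new subcube,
\begin{equation}\label{eqn:each}
T^{c^{(j)}}=\sum_ig_{ji}h_{ji}+R_j+E_j ,
\end{equation}
where the $g_{ji}$ and $h_{ji}$ are as in Theorem \ref{thm:top}, $\deg R_j<t$, and $|E_j|\le\beta n^{O(1)}$. If $t=0$, then $T^{c^{(j)}}$ is a constant of norm at most $2\beta n^{C_0}$, and \eqref{eqn:each} holds with only the term $E_j$.

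Add the pairs $(P_\nu(g),T_\nu/\Delta)$ to the list of pairs $(G_i,h_i)$. Their degrees are at most $d-t$ and $t$. Add each $g_{ji}$ to the list $g$, with a variable $c_{ji}$ of weight $t-\deg h_{ji}$. Replace $F$ by the restriction to the new subcube of
\begin{equation*}
F(c,x)-T^c(x)+\Delta^{-1}\sum_jp_j(c)\Big(\sum_ic_{ji}h_{ji}(x)+R_j(x)\Big).
\end{equation*}
This satisfies the degree conditions for stage $t-1$. By \eqref{eqn:split} and \eqref{eqn:each}, the error in \eqref{eqn:invariant} changes by $\Delta^{-1}\sum p_j(g(x))E_j(x)$, which has norm at most $\beta n^{O(1)}$. This completes the step.

In all we have fixed $O(n^{\epsilon/2})\le n^\epsilon$ variables, and (i) holds. For (iii), suppose $|f(\xi)|\le\beta$ and some $G_i(\xi)\ne0$. Consider the first step at which such a $G_i$ was added. At that step all earlier $G_i$ vanish at $\xi$ and $g(\xi)$ is unpopular. By \eqref{eqn:unpopular}, the total probability is at most $(d+1)n^{-B-1}\le n^{-B}$.

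\section{The Proof of Theorem \ref{thm:quad}}

We may assume $\P(f(\xi)=0)=\rho$. Write $\|t\|$ for the distance from $t$ to the nearest integer. The main step is the following lemma.

\begin{lemma}\label{lemma:bohr}
There are a finitely generated subgroup $\mathcal G\subset\C$, a set $\Theta$ of Haar measure at least $\rho/2$ in the torus $\mathrm{Hom}(\mathcal G,\R/\Z)$, and a decomposition $A=A_1+A_2+A_3$ with $A_1$ and $A_3$ as in Theorem \ref{thm:quad}, such that every entry $v$ of $A_2$ lies in $\mathcal G$ and satisfies
\begin{equation*}
\|\theta(v)\|\le\frac{\log^{11}n}{n}\qquad\text{for all }\theta\in\Theta.
\end{equation*}
\end{lemma}

Given the lemma, we can finish as Nguyen and Vu do in the linear case. We use their long range inverse theorem \cite{NV}, in which $NV$ denotes the set of sums of $N$ elements of $V$.

\begin{theorem}\label{thm:longrange}
Fix $\gamma>0$. Let $V$ be a finite subset of a torsion-free abelian group with $0\in V$, and suppose $|NV|\le N^\gamma|V|$ for some integer $N\ge2$. Then $V$ lies in a progression of rank $r=O(\gamma)$ and volume $O_\gamma(N^{-r}|NV|)$.
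\end{theorem}

Let $V$ consist of $0$ and the entries of $A_2$, and let $N=\lfloor n/(6\log^{11}n)\rfloor$. Let $\mu$ be the measure of $\Theta$. Each $v\in NV$ has $\cos2\pi\theta(v)\ge1/2$ on $\Theta$, so the Fourier coefficient of $1_\Theta$ at $v$ has absolute value at least $\mu/2$. By Bessel's inequality, $|NV|\le4/\mu\le8/\rho\le N^{B+1}$. Theorem \ref{thm:quad} now follows from Theorem \ref{thm:longrange}.

\subsection{The proof of Lemma \ref{lemma:bohr}}

We first use Theorem \ref{thm:top} to reduce to logarithmically many frequencies $\theta$. We then show that these can be made simultaneously small on almost every row by subtracting a few other rows.

\textbf{Step 1: Reducing the number of frequencies.}
Apply Theorem \ref{thm:top} with $\beta=0$ and $\epsilon=1/2$. We may assume that the $g_i$ and $h_i$ are multilinear and do not involve the variables in $W$. Let $f'$ be the sum of the terms $g_ih_i$ with $\deg g_i=2$, and let $A'$ be its matrix, which we also view as a bilinear form. The entries of $A'$ are integer combinations of $O(1)$ numbers $v_1,\dots,v_k$, with coefficients at most $n^{C}$ in absolute value. Off the diagonal and outside the rows and columns in $W$, the matrix $A-A'$ agrees with a matrix of rank $O(1)$.

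Fix the variables in $W$ so that $f=0$ still has probability at least $\rho$. Then
\begin{equation*}
f=f'+\sum_{\deg g_i=1}g_ih_i+(\text{an affine function}).
\end{equation*}
Let $\mathcal G$ be generated by the $v_i$ and the coefficients of the $h_i$ and of this affine function. Since $\int\E\,e(\theta(f))\,d\theta\ge\rho$, the set $\Theta_0$ of those $\theta$ with $|\E\,e(\theta(f))|\ge\rho/2$ has measure at least $\rho/2$. So does $\Theta=\{4\theta:\theta\in\Theta_0\}$.

Let $\theta\in\Theta_0$, and let $g$ be the vector of those $g_i$ which are linear. It takes $n^{O(1)}$ values, so for some value $c$ we have $|\E\,e(\theta(f))1_{g=c}|\ge n^{-O(1)}$. On the event $g=c$, the difference $f-f'$ agrees with an affine function. Writing $1_{g=c}=\int e(\alpha\cdot(g-c))\,d\alpha$, we find a real affine function $\lambda$ with
\begin{equation*}
|\E\,e(\theta(f'(\xi))+\lambda(\xi))|\ge n^{-O(1)}.
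\end{equation*}
Now let $X\subseteq[n]$, and let $\eta$ be the restriction of $(\xi-\xi')/2$ to $X$. Cauchy-Schwarz gives
\begin{equation*}
\E\prod_{j\notin X}|\cos4\pi\theta(A'(\eta,e_j))|\ge n^{-O(1)}.
\end{equation*}
Since $|\cos t|\le\exp(-\frac12\sin^2t)$, every $\theta\in\Theta$ satisfies $\E\,\Psi_\theta(\eta)\ge n^{-O(1)}$, where
\begin{equation*}
\Psi_\theta(x)=\exp\Big(-\frac12\sum_{j\notin X}\sin^2\pi\theta(A'(x,e_j))\Big).
\end{equation*}
For integer vectors $x$ we have $\Psi_\theta(x)=\E\,e(\alpha^\theta\cdot x)$. Here $\alpha^\theta_i=\theta(A'(e_i,y))$, and $y$ is the $\frac12$-walk on $[n]\setminus X$. Bounding the characteristic function of $\eta$ as before gives
\begin{equation}\label{eqn:bias}
\E\exp\Big(-\sum_{i\in X}\sin^2\pi\alpha_i^\theta\Big)\ge n^{-O(1)}\qquad(\theta\in\Theta).
\end{equation}

Choose a maximal tuple $\theta_1,\dots,\theta_s$ in $\Theta$ such that any two of its $2^s$ subset sums differ by at least $n^{-C-3}$ on one of $v_1,\dots,v_k$. By pigeonhole, $s=O(\log n)$. By maximality, each $\theta\in\Theta$ agrees on every $v_i$, to within $n^{-C-3}$, with a combination of the $\theta_a$ having coefficients in $\{0,\pm1\}$.

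\textbf{Step 2: Subtracting a few rows.}
Partition $[n]$ into $\lceil\log^2n\rceil$ blocks of nearly equal size, and let $X$ be one of them. Put $\Lambda=\lceil\log^4n\rceil$ and $q=\lfloor n/\log^9n\rfloor$, and let $P$ be the largest integer with $4^P\le n/\log^{12}n$. For integer vectors $x$ define $\nu(x)\ge0$ by
\begin{equation*}
\nu(x)^2=\sum_{a=1}^s\sum_{p=0}^P\sum_{j\notin X}\sin^2\pi\theta_a(2^pA'(x,e_j)).
\end{equation*}
The function $\nu$ is even and satisfies the triangle inequality. Call $D\subseteq X$ \textbf{dissociated} if $\nu(x)^2>\Lambda$ for every nonzero vector $x$ supported on $D$ with entries in $\{0,\pm1\}$.

\begin{claim}\label{claim:diss}
The block $X$ does not contain $q$ disjoint dissociated sets of size $\Lambda$.
\end{claim}

\begin{proof}
We have $e^{-\nu(x)^2/2}=\prod_{a,p}\Psi_{\theta_a}(2^px)=\E\,e(\alpha\cdot x)$, where $\alpha=\sum_{a,p}2^p\alpha^{a,p}$ and the $\alpha^{a,p}$ are independent, with $\alpha^{a,p}$ a copy of $\alpha^{\theta_a}$. Since $s(P+1)4^P\le q$,
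\begin{equation*}
\sin^2\pi\alpha_i\le q\sum_{a,p}\sin^2\pi\alpha_i^{a,p}.
\end{equation*}
By \eqref{eqn:bias}, it follows that $\E\exp(-q^{-1}\sum_{i\in X}\sin^2\pi\alpha_i)\ge e^{-O(\log^3n)}$. So by the AM-GM inequality, among any $q$ disjoint subsets of $X$ there is a set $D$ such that
\begin{equation}\label{eqn:lower}
\E\,e^{-\nu(w)^2/2}=\E\exp\Big(-\sum_{i\in D}\sin^2\pi\alpha_i\Big)\ge e^{-O(\log^3n)},
\end{equation}
where $w$ is the $1$-walk on $D$.

Suppose $D$ is dissociated and $|D|=\Lambda$. For an absolute constant $c>0$, each coordinate of $w$ can be generated by first declaring it \textit{free} with probability $2c$, and choosing it uniformly from $\{0,1\}$ if it is free. Condition on the set of free coordinates and on the values of the others. By the triangle inequality, at most one choice of the free coordinates gives $\nu(w)\le\sqrt\Lambda/2$. Hence $\E\,e^{-\nu(w)^2/2}\le(1-c)^\Lambda+e^{-\Lambda/8}$, which contradicts \eqref{eqn:lower}.
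\end{proof}

Discard from $X$ a maximal family of disjoint dissociated sets of size $\Lambda$. By the claim, this removes fewer than $q\Lambda$ rows. Let $D$ be a maximal dissociated subset of what remains, so that $|D|<\Lambda$. For each remaining row $i$ there is a vector $x_i$ with $\nu(x_i)^2\le\Lambda$ such that $e_i-x_i$ is supported on $D$ and has entries in $\{0,\pm1\}$. (For $i\in D$ take $x_i=0$.) We write
\begin{equation}\label{eqn:rows}
A'(e_i,e_j)=A'(e_i-x_i,e_j)+A'(x_i,e_j).
\end{equation}
As $i$ ranges over the remaining rows of $X$, the first term defines a matrix of rank less than $\Lambda$.

Call a column $j\notin X$ \textbf{good} for $i$ if it contributes at most $\Lambda\log^2n/n$ to $\nu(x_i)^2$. All but $n/\log^2n$ of the columns outside $X$ are good. Let $j$ be good, and let $v=A'(x_i,e_j)$. Then $\|2^p\theta_a(v)\|\le\log^3n/\sqrt n<1/4$ for all $a$ and all $p\le P$. Doubling therefore never wraps around the circle, and
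\begin{equation*}
\|\theta_a(v)\|\le2^{-P}\frac{\log^3n}{\sqrt n}\le\frac{2\log^9n}{n}.
\end{equation*}
The number $v$ is an integer combination of $v_1,\dots,v_k$ with coefficients at most $\Lambda n^C$. So by the choice of $\theta_1,\dots,\theta_s$, every $\theta\in\Theta$ has
\begin{equation*}
\|\theta(v)\|\le\frac{2s\log^9n}{n}+k\Lambda n^{-3}\le\frac{\log^{11}n}{n}.
\end{equation*}

\textbf{Step 3: Assembling the decomposition.}
Let $A_1$ be the sum of the bounded rank matrix from Step 1 and the first terms of \eqref{eqn:rows}, taken over all blocks. Its rank is $O(\log^6n)$. Let the $(i,j)$ entry of $A_2$ be $A'(x_i,e_j)$ if row $i$ was not discarded and $j$ is good for $i$, and zero otherwise. Then $A_3=A-A_1-A_2$ is supported on the rows and columns in $W$, the diagonal blocks, the discarded rows, and the pairs which are not good. These make up $O(n^2/\log^2n)$ entries, and the lemma follows.

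\section{Extensions of the Main Results and Conjectures}

\subsection{Optimal volume in higher degrees}
Theorem \ref{thm:main} loses nothing in the probability, but it does not relate the heights of the $G_i$ to that probability in a sharp way. Theorem \ref{thm:quad} does so only for $d=2$, and at the cost of a polylogarithmic rank. We expect the following, but have not proved it.

\begin{conjecture}
Fix $d\ge2$ and $B,\epsilon>0$, and let $f$ be a complex polynomial of degree $d$ with $\rho=\sup_c\P(f(\xi)=c)\ge n^{-B}$. If $n$ is large, then after changing $\epsilon n^d$ coefficients and subtracting $O(1)$ products of polynomials of lower degree, the coefficients of $f$ lie in a progression of some rank $r=O(1)$ and volume at most $\rho^{-1}n^{-dr/2+\epsilon}$.
\end{conjecture}

\subsection{Smaller probabilities}
Our constants are effective but large. Each use of Lemma \ref{lemma:step} costs an exponential, so $C$ grows like a tower in $B/\epsilon$ whose height depends on $d$. Polynomial dependence would extend the theory to stretched exponential probabilities.

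\begin{conjecture}
In Theorem \ref{thm:top} with $\beta=0$, one may take $C=(2+B/\epsilon)^{O_d(1)}$, provided that $W$ is allowed to have size $Cn^\epsilon$.
\end{conjecture}

\end{document}
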